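\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\HH}{\mathbb H}\newcommand{\OO}{\mathcal O}
\newcommand{\Fix}{\operatorname{Fix}}\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title{Zermelo navigation and Finsler spheres of scalar flag curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the closed simply connected Finsler manifolds of scalar flag curvature in every dimension $n\ge3$. Nothing is assumed about the form of the metric, its reversibility or the sign of its curvature. These manifolds are in bijection with an open class of $n$-spheres in $\C^{n+1}$, endowed with a diagonal linear flow and taken up to polynomial automorphisms. Geodesics come from boundaries of holomorphic discs, and Zermelo navigation becomes a change of the linear flow. It follows that each of these metrics has the same lengths of closed geodesics as a Katok metric.
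\end{abstract}
\maketitle

\section{Introduction}

A Finsler metric has \emph{scalar flag curvature} if the curvature of a flag depends only on its pole. In dimension at least three, the Riemannian metrics with this property are the space forms. The Finslerian class is much larger. It contains all metrics of constant flag curvature, and all the projectively flat metrics of Hilbert's fourth problem \cite{Po}. It is stable under the addition of closed one-forms and under Zermelo navigation with a homothetic wind; Javaloyes and Vit\'orio \cite{JV} proved the latter for arbitrary conic pseudo-Finsler metrics.

The classification of this class is a long-standing problem, and the known results impose an ansatz or a further condition. Randers metrics of constant flag curvature were classified in \cite{BRS}, and those of scalar flag curvature locally in \cite{Fe} (see also \cite{IJM}). Closed examples of negative curvature and dimension at least three are Randers \cite{MS}, and reversible spheres of constant curvature are round \cite{KM}. For non-reversible spheres of constant curvature there are Bryant's constructions \cite{Br} and, in dimension two, the results of \cite{BFIMZ,LMe}.

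In this paper we treat all closed simply connected manifolds $M$ of dimension $n\ge 3$. For $w\in(0,\infty)^{n+1}$ write $e^{itw}=\operatorname{diag}(e^{itw_0},\dots,e^{itw_n})$. Let $\iota:M\to\C^{n+1}$ be a smooth map such that
\[
j:\R\times M\longrightarrow\C^{n+1},\qquad j(t,x)=e^{itw}\iota(x),
\]
is a covering of a compact totally real submanifold $\Sigma$. An \emph{attached disc} is a smooth map $h$ of the closed unit disc to $\C^{n+1}$, holomorphic inside, with boundary in $\Sigma$. Its boundary lifts to $\R\times M$, with velocity $(\dot t,\dot x)$. The bundle $h^*T\C^{n+1}$, with the real structure $h^*T\Sigma$ along the boundary, doubles to a holomorphic bundle on $\C\PP^1$. We call $h$ \emph{standard} if it is not constant and this bundle is
\[
\OO(2)\oplus\OO(1)^{n-1}\oplus\OO .
\]
The first summand is then the tangent bundle of the disc. Unparametrized standard discs form a manifold of dimension $2n-1$, whose tangent space at $h$ consists of the real sections of the normal bundle $\OO(1)^{n-1}\oplus\OO$ (see \cite{Le}).

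\begin{defi}\label{adm}
The pair $(w,\iota)$ is \emph{admissible} if this manifold has a compact component $\mathcal M$ with the following properties. First, $\dot t>0$ along the boundaries of its discs. Second, $(t,\dot x/\dot t)$ maps the manifold of their lifted boundaries with a marked point diffeomorphically onto $\R\times SM$, where $SM$ is the unit sphere bundle of some Finsler metric $F$.
\end{defi}

Our main result is
\begin{thm}\label{main}
Let $M$ be closed and simply connected, of dimension $n\ge3$.
\begin{enumerate}[(i)]
\item If $(w,\iota)$ is admissible, then $F$ has scalar flag curvature, and the lifted boundaries of the discs of $\mathcal M$ are the graphs $(t,\gamma(t))$ of its unit speed geodesics. Moreover,
\begin{equation}\label{formula}
F(v)=\min\{\tau:\ (\tau,v)\text{ is a velocity of the lifted boundary of an attached disc}\}.
\end{equation}
\item Every Finsler metric of scalar flag curvature on $M$ arises from an admissible pair.
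\item Two admissible pairs define the same metric if and only if $\iota'=G\circ\iota$ for a polynomial automorphism $G$ of $\C^{n+1}$ with $G\circ e^{itw}=e^{itw'}\circ G$.
\end{enumerate}
\end{thm}

\noindent The datum $\iota$ is not subject to any differential equation:
\begin{thm}\label{open}
Let $(w,\iota)$ be admissible. If $\Sigma'$ is an $e^{itw}$-invariant submanifold close enough to $\Sigma$, and $\iota':M\to\Sigma'$ is close enough to $\iota$ (in the $C^\infty$ topology), then $(w,\iota')$ is admissible.
\end{thm}

\noindent The weights $w$ are those produced by navigation on the round sphere. Recall that a \emph{Katok metric} is the translation of the round metric by a Killing field of norm less than one.
\begin{cor}\label{katok}
If $F$ is scaled so that $\sum w_j=n+1$, then the family $(w_j)$ is invariant under $w_j\mapsto2-w_j$. The closed geodesics of $F$, iterates included, have the same set of lengths as those of the Katok metric with rotation speeds $|w_j-1|$.
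\end{cor}

In \S2 we show that the geodesics refocus, and we use navigation to make the geodesic flow periodic, as is done for constant curvature in \cite{BFIMZ}. In \S3 we count the closed geodesics. The count resembles the perfectness theorems of \cite{RW,MR}. We obtain it from Smith's inequality, borrowing an idea from Reeb dynamics \cite{CGG}.

In \S4 we complexify the geodesics and get an affine cone with at most one singular point. This follows the twistor method of LeBrun and Mason \cite{LM1,LM2}. Related structures on spaces of geodesics appear in \cite{Br,Me}, and weighted projective planes appear in \cite{LMe}.

The main difficulty is to show that the cone is $\C^{n+1}$. We do this in \S5 by proving a weighted form of the Kobayashi--Ochiai theorem \cite{KO}, using rational curves on orbifolds \cite{LZ}. Theorems \ref{main} and \ref{open} are proved in \S6, and \S7 contains conclusions and consequences.

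\section{Refocusing and Zermelo navigation}

From now on $M$ is closed and simply connected and $n\ge3$. Finsler metrics are smooth off the zero section and strongly convex, but need not be reversible.

\subsection{Jacobi fields}
Let $\varphi_t$ be the geodesic flow on $SM$, $X$ its generator and $\eta$ the Hilbert form. For $u\in S_xM$ let $\gamma_u$ be the geodesic with velocity $u$, and $E_u\subset T_xM$ the $g_u$-orthogonal complement of $u$. We identify $\ker\eta_u\subset T_uSM$ with the space $\mathcal J_u$ of normal Jacobi fields along $\gamma_u$. For $e\in E_u$, let $e^h$ and $e^v$ have initial data $(e,0)$ and $(0,e)$, so that $d\eta(e^v,e^h)=g_u(e,e)$.

If $F$ has scalar flag curvature $K$, then parallel transport gives $\mathcal J_u=E_u\otimes\mathcal S_u$, where $\mathcal S_u$ is the space of solutions of
\begin{equation}\label{jac}
y''+K(\varphi_tu)\,y=0.
\end{equation}
Conversely, the shape of the Jacobi curve detects scalar curvature.

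\begin{lemma}\label{circle}
Suppose that $\mathcal J_u\cong E\otimes\R^2$ in such a way that the fields vanishing at time $t$ form $E\otimes\ell(t)$, where $\ell:\R\to\R\PP^1$ is an immersion. Then the curvature operator along $\gamma_u$ is scalar, and the decomposition is $E_u\otimes\mathcal S_u$ up to isomorphisms of the factors.
\end{lemma}
\begin{proof}
Write $\ell(t)=\ker\epsilon(t)$ with $\det(\epsilon,\epsilon')$ constant, so that $\epsilon''=-\kappa\epsilon$ for a function $\kappa$. In a parallel frame, the field $e\otimes a$ is $\epsilon(t)(a)A(t)e$ with $A(t)$ invertible. If $\mathcal R$ is the curvature operator, the Jacobi equation reads $2\epsilon'\otimes A'+\epsilon\otimes(A''+\mathcal RA-\kappa A)=0$. Hence $A'=0$ and $\mathcal R=\kappa$.
\end{proof}

\subsection{The antipodal map}
\begin{prop}\label{refocus}
Let $F$ have scalar flag curvature. There are a diffeomorphism $\alpha$ and a smooth function $T>0$ on $M$ such that every unit speed geodesic from $x$ has its first conjugate point at time $T(x)$, reaches $\alpha(x)$ at that time, and minimizes until then. Moreover, $M$ is homeomorphic to $S^n$ and $\alpha^*F=F+dT$.
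\end{prop}
\begin{proof}
Some geodesic from $x$ has a conjugate point, since otherwise $\exp_x$ would be a covering. So the first conjugate time $T(u)$ is finite on a non-empty open subset of $S_xM$. It is smooth there, being a simple zero of a solution of \eqref{jac}.

All normal Jacobi fields vanishing at $0$ vanish at $T(u)$. Therefore $u\mapsto\gamma_u(T(u))$ has differential $dT\otimes\dot\gamma_u(T)$. Near a point where $dT\ne0$, this map would be $c\circ T$ for a curve $c$ with $\dot c(T(u))=\dot\gamma_u(T(u))$. The level sets of $T$ have dimension $n-2\ge1$, so distinct geodesics would have the same velocity at the same time, which is absurd. Hence $T$ is locally constant where it is finite, and its finite level sets are open and closed. This defines $T(x)$ and $\alpha(x)$.

The final velocity map $S_xM\to S_{\alpha(x)}M$ is an injective immersion, hence a diffeomorphism. So, as in \cite[\S2]{BFIMZ}, $\exp_x$ induces a local homeomorphism from the closed ball of radius $T(x)$, with its boundary collapsed, to $M$. It is a homeomorphism because $M$ is simply connected, and this gives minimality.

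Finally, differentiating $\alpha(\gamma_u(t))=\gamma_u(t+T(\gamma_u(t)))$ gives $d\alpha(u)=(1+dT(u))\dot\gamma_u(T)$. The factor is positive by Sturm's theorem. Thus $\alpha^*F=F+dT$, and $\alpha$ is a local, hence global, diffeomorphism.
\end{proof}

\subsection{Normalized and periodic metrics}
We call a metric of scalar flag curvature \emph{normalized} if $T\equiv\pi$, and \emph{periodic} if moreover $\alpha$ has finite order. For a normalized metric, $\alpha$ is an isometry without fixed points, and
\begin{equation}\label{dist}
\varphi_\pi=d\alpha,\qquad d(x,y)+d(y,\alpha x)=\pi\quad\text{for all }x,y .
\end{equation}
The zeros of a non-zero real solution of \eqref{jac} then form a coset of $\pi\Z$, so that $\PP(\mathcal S_u)=\R/\pi\Z$.

\begin{lemma}\label{normal}
\begin{enumerate}[(a)]
\item Up to a constant factor, a metric of scalar flag curvature is $F_0+df$ with $F_0$ normalized.
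\item Let $F$ be normalized and let $\Gamma$ be the closure of $\langle\alpha\rangle$ in its isometry group. There are arbitrarily small $W\in\operatorname{Lie}\Gamma$ such that the translation $F_W$ of $F$ by $W$ is periodic.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) As in \cite{JLP}, $\alpha$ preserves $F(v)+F(-v)$, so the closure of $\langle\alpha\rangle$ is a compact Lie group. Its elements change $F$ by closed one-forms. The average $F_0$ of $F$ is therefore an $\alpha$-invariant Finsler metric of the form $F-df$. It has scalar flag curvature (see \cite{IJM}) and the same antipodal map, so its function $T$ is constant.

(b) Let $\psi^W_t$ be the flow of $W$. By \cite[Theorems 1.2 and 1.3]{JV}, $F_W$ has scalar flag curvature and its unit speed geodesics are the curves $\psi_t^W(\gamma(t))$. So $F_W$ is normalized, with antipodal map $\psi^W_\pi\circ\alpha$. Elements of finite order are dense in the compact abelian group $\Gamma$.
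\end{proof}

We call the graphs $(t,\gamma(t))$ of unit speed geodesics \emph{null geodesics}. Both reductions are changes of coordinates on $\R\times M$ which carry null geodesics to null geodesics, namely
\begin{equation}\label{change}
(t,x)\mapsto(t-f(x),x)\qquad\text{and}\qquad(t,x)\mapsto(t,\psi_t^W(x)).
\end{equation}

\section{Closed geodesics of a periodic metric}

Let $F$ be periodic. For $k\in\Z$ put $\mu(k\pi)=1+\dim\Fix\alpha^k$, with $\dim\emptyset=-1$. For $t\notin\pi\Z$ let $\mu(t)$ be the sum of $\frac12(\dim Z+1)$ over the components $Z$ of $\Fix\varphi_t\subset SM$. Homology in this section has coefficients in $\Z/2$, and $\emptyset$ is a sphere of dimension $-1$.

\begin{prop}\label{count}
Each $\Fix\alpha^k$ is a homology sphere, and
\[
\mu(k\pi)+\mu((k+1)\pi)+2\sum_{k\pi<t<(k+1)\pi}\mu(t)=n+1 .
\]
\end{prop}

\subsection{Displacement functions}
Write $t=k\pi+s$ with $0<s<\pi$, and put
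\[
\psi=\alpha^{-k},\qquad \delta_k(x)=d(x,\psi x),\qquad U_t=\{\delta_k<s\}.
\]
The function $\delta_k$ is smooth where $0<\delta_k<\pi$. By the first variation formula, its critical points at level $s$ are the feet of the vectors $u$ with $\varphi_su=d\psi(u)$, that is, of $\Fix\varphi_t$. This set is a manifold, because the flow is a circle action. It embeds in $M$, because $s<\pi$. We call $t$ \emph{regular} if $\Fix\varphi_t$ is empty. The other values form a discrete subset of $\pi\Q$.

\begin{lemma}\label{bott}
The critical manifolds of $\delta_k$ in $\{0<\delta_k<\pi\}$ are non-degenerate and of odd dimension. Their index $\lambda$ satisfies $(-1)^\lambda=(-1)^{n-1}\deg\psi$.
\end{lemma}
\begin{proof}
Let $u\in\Fix\varphi_t$. Let $P\in O(E_u)$ be $d\psi$ followed by parallel transport back along $\gamma_u$; then $\det P=\deg\psi$. Let $y_1,y_2$ solve \eqref{jac} with initial data $(1,0)$ and $(0,1)$.

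The coefficient of \eqref{jac} has period $s$, and the monodromy $\mathsf M$ shifts $\PP(\mathcal S_u)=\R/\pi\Z$ by $s$. So $\mathsf M$ is elliptic, with trace $y_1(s)+y_2'(s)=2\cos\theta\in(-2,2)$. The Hessian of $\delta_k$ has $u$ in its kernel. On $e\in E_u$ it is the index form of the Jacobi field with end values $e$ and $Pe$, which equals
\[
\frac{2}{y_2(s)}\bigl(\cos\theta\,|e|^2-\langle Pe,e\rangle\bigr),\qquad y_2(s)>0 .
\]
Its kernel in $E_u$ has dimension twice the multiplicity of $e^{i\theta}$ in $P$. So does the fixed space of $d\varphi_t=P^{-1}\otimes\mathsf M$ on $\mathcal J_u$. This proves the first claim. Modulo $2$, the index is $\dim\ker(P-1)\equiv n-1-\dim\ker(P+1)$, which proves the second.
\end{proof}

\subsection{Proof of Proposition \ref{count}}
Let $b(t)$ be the sum of the reduced Betti numbers of $U_t$. This function is periodic and locally constant on regular values. For regular $t$ we claim that
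\begin{equation}\label{double}
b(-t)=b(t),\qquad b(t)\le\max\{b(2t),1\}\quad\text{if }t\notin\pi\Q .
\end{equation}
By \eqref{dist}, $\{\delta_k>s\}=U_{-t}$, so the first relation is Alexander duality. In the second we may then assume $s<\pi/2$. Consider
\[
V=\{(x,y):\ d(x,y)^2+d(y,\psi^2x)^2<2s^2\}.
\]
The involution $(x,y)\mapsto(\psi^{-1}y,\psi x)$ preserves $V$, and its fixed set is a copy of $U_t$. The first projection maps $V$ onto $U_{2t}$. On a fibre, the $C^1$ function defining $V$ has a single critical point, the midpoint of the segment from $x$ to $\psi^2x$, because geodesics shorter than $\pi$ minimize. The fibres are thus contractible, and the submersion $V\to U_{2t}$ is a homotopy equivalence. Smith's inequality now gives \eqref{double}.

For almost every $t$, some $2^lt$ lies in $(0,\pi)$ modulo the period, and there $U_{2^lt}=M$. Hence $b(t)\le1$ for all regular $t$.

For small $s$, the sets $U_{k\pi+s}$ are homotopy equivalent and form a neighbourhood basis of $\Fix\psi$. So they have the homology of $\Fix\psi$. Since the critical manifolds have odd dimension, $\chi(U_t)=\chi(\Fix\psi)=1+(-1)^n\deg\psi$ throughout $(k\pi,(k+1)\pi)$. This number is even, so $b(t)=1$. Thus $\Fix\psi$ and each regular $U_t$ are homology spheres, and the dimension $e(t)$ of the latter satisfies $(-1)^{e(t)}=(-1)^n\deg\psi$.

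Let $t$ be critical, and let $e_\pm$ be the values of $e$ just after and just before $t$. The relative homology of the two sublevel sets has rank at most $2$, and each critical component contributes at least $2$. So there is one component $Z$, and
\[
\{\lambda,\ \lambda+\dim Z\}=\{e_-+1,\ e_+\}.
\]
By Lemma \ref{bott}, $\lambda\equiv e_-+1$ modulo $2$. Hence $\lambda=e_-+1$ and $e_+-e_-=\dim Z+1=2\mu(t)$. Finally, $e=\mu(k\pi)-1$ just after $k\pi$ and, by duality, $e=n-\mu((k+1)\pi)$ just before $(k+1)\pi$. Adding the jumps proves the formula. \qed

\section{The twistor cone}

\subsection{Complexifying the geodesics}\label{s41}
Let $F$ be normalized. Put
\[
\Sigma_F=(\R\times M)/\bigl((t,x)\sim(t+\pi,\alpha x)\bigr),\qquad\Phi_s(t,x)=(t+s,x).
\]
Null geodesics close up in $\Sigma_F$. We use $m=y'(0)/y(0)$ as a coordinate on the projective line of complex solutions of \eqref{jac}. Let $\overline\HH\subset\C\PP^1$ be the closure of the upper half-plane, and $B=SM\times\overline\HH$. Define
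\[
q:\partial B\to\Sigma_F,\qquad q(u,m)=(t,\gamma_u(t)),
\]
where $t$ is any zero of the real solution with coordinate $m$. This is a bundle with fibres $S_xM$. Since $m=-y_1(t)/y_2(t)$, we have $\partial t/\partial m>0$. The flow lifts to $B$ by $\Phi_s(u,y)=(\varphi_{-s}u,\,y(\cdot-s))$, with generator $\xi=-X+(m^2+K)\partial_m$ modulo $\partial_{\bar m}$.

The fibres of $q$ are tangent to vectors
\[
D_e=e^h+m\,e^v+\lambda_e(u,m)\,\partial_m,\qquad e\in E_u,
\]
because $e^h+me^v$ is a Jacobi field vanishing at $t$.

\begin{lemma}\label{lax}
The functions $\lambda_e$ are polynomial in $m$. The span of the $D_e$ extends holomorphically to all $m\in\C\PP^1$, and it remains involutive and invariant under $\xi$.
\end{lemma}
\begin{proof}
Take a local frame $e_i$ of $E$ and put $Z_i=e_i^h+me_i^v$. For real $m$, involutivity gives
\[
[Z_i,Z_l]+\lambda_i\,e_l^v-\lambda_l\,e_i^v\in\operatorname{span}\{Z_1,\dots,Z_{n-1}\}.
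\]
Since $n\ge3$ we can choose $l\ne i$. Reducing by $e_k^h\equiv-me_k^v$ and taking the $e_l^v$-component expresses $\lambda_i$ as a polynomial in $m$. The same argument applies in the chart $-1/m$. The bracket relations are then polynomial identities in $m$, so they hold for complex $m$.
\end{proof}

Let $Y^\times$ be obtained from $B\times\R$, with coordinates $(u,m,\rho)$, by collapsing the fibres of $q$. It is the union of $Y^\circ=SM\times\HH\times\R$ and $S=\Sigma_F\times\R$. We identify $\Sigma_F$ with $\Sigma_F\times\{0\}$.

\begin{prop}\label{cone}
The space $Y^\times$ is a complex manifold of dimension $n+1$ with the following properties.
\begin{enumerate}[(a)]
\item The formula $\Phi_{s+i\sigma}(\cdot,\rho)=(\Phi_s(\cdot),\rho-\sigma)$ defines a holomorphic action of $\C$. The isometries of $F$ act holomorphically and commute with it.
\item Near each point of $S$ there are smooth coordinates $(\tau,z)\in\C\times\C^n$, holomorphic to infinite order along $S=\{\im z=0\}$, with $\tau=t-i\rho$ and $z=x$ on $S$, and
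\begin{equation}\label{kink}
\rho=-\im\tau+F(\operatorname{Re}z,\im z)+O(|\im z|^2).
\end{equation}
\item The submanifold $\Sigma_F$ is totally real, and the maps $h_u(m)=(u,m,0)$ are standard discs.
\item On $Y^\circ$ the Levi form of $\rho$ is non-negative. Its kernel is spanned by the directions of the discs and of the $\C$-orbits.
\end{enumerate}
\end{prop}
\begin{proof}
On $Y^\circ$ let $T^{0,1}$ be spanned by $\partial_{\bar m}$, the $D_e$ and $\xi-i\partial_\rho$. It meets its conjugate trivially, because $\im m>0$, and it is involutive by Lemma \ref{lax}. So $Y^\circ$ is a complex manifold, and (a) holds on it. We have $d^c\rho:=-d\rho\circ J=-\eta$, and
\[
-i\,dd^c\rho(\overline{D_e},D_e)=2\im m\;g_u(e,e),
\]
which gives (d).

We now extend the complex structure across $S$ (compare \cite{EG,LM1}). By $\Phi$-invariance it suffices to work over $0<t<\pi$, where $m$ is finite, and over a coordinate patch of $M$. The functions $t-i\rho$ and $x^l$ on $\partial B\times\R$ are annihilated by the $D_e$ and by $\xi-i\partial_\rho$. Let $\tau$ and $z^l$ be almost analytic extensions of them in $m$. Their derivatives along these fields are almost analytic and vanish for real $m$. So $d\tau$ and $dz^l$ annihilate $T^{0,1}$ to infinite order in $b=\im m$.

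With $b'=b\,\partial t/\partial m$ we have
\[
\im\tau=-\rho+b'+O(b^2),\qquad\im z=b'\,\dot\gamma_u(t)+O(b^2).
\]
The map $(u,m)\mapsto(t,\dot\gamma_u(t))$ is a diffeomorphism from $SM\times\R$ onto $(0,\pi)\times SM$. Hence $(\tau,z)$ identifies $B\times\R$, near its boundary, with the oriented real blow-up of $\C\times\C^n$ along $\C\times\R^n$. The collapse becomes the blow-down, and \eqref{kink} follows.

In our frame of $T^{0,1}$, the components along $\partial_\tau,\partial_z$ are $O(b^\infty)$, with all their derivatives. The determinant of the frame and its conjugate, and the Jacobian of $(\tau,z)$, are bounded below by powers of $b$. So the inverse of the matrix of the remaining components grows at most like a power of $1/b$. The complex structure therefore differs from the standard one by a tensor which extends smoothly by zero to $\{\im z=0\}$. The Newlander--Nirenberg theorem provides holomorphic charts. A continuous map which is holomorphic off a proper real submanifold is holomorphic. So the charts are compatible, and (a) and (b) hold.

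By (b), $\Sigma_F$ is totally real. The differential of the collapse identifies the doubled bundle of $h_u$ with
\[
\bigl((T_uSM\otimes\OO)\oplus T\C\PP^1\bigr)\big/\operatorname{span}\{D_e\}.
\]
Its quotient by $T\C\PP^1=\OO(2)$ is $\OO(1)^{n-1}\oplus\OO$, where $\OO$ is spanned by $X$. The extension splits since $H^1(\OO(1))=H^1(\OO(2))=0$. This proves (c).
\end{proof}

\begin{lemma}\label{weight}
Let $\Sigma_F$ be immersed as a totally real submanifold of a complex $(n+1)$-manifold. Suppose that $\Phi_s$ extends to a holomorphic flow and that the closed null geodesics bound standard discs. If $\Omega$ is a continuous nowhere zero $(n+1,0)$-form with $\Phi_s^*\Omega=e^{ias}\Omega$, then $a=n+1$.
\end{lemma}
\begin{proof}
On positive frames of $\R\times M$, the argument of $\Omega$ is $at+\theta(x)$ for a continuous function $\theta$. A standard disc has Maslov index $n+1$, so $a\pi+\theta(\alpha x)-\theta(x)=(n+1)\pi$. Sum along an orbit of $\alpha$ and use that $\theta$ is bounded.
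\end{proof}

\subsection{The affine cone}
Suppose now that $F$ is periodic, with $\alpha^{k_0}=\mathrm{id}$. Then $\Phi$ has period $T_0=k_0\pi$. It defines an action of $\C^*$ with finite stabilizers, whose quotient is a compact complex orbifold $\mathcal P$. Let $L$ be the orbifold line bundle whose sections are the functions of weight one on $Y^\times$.

\begin{prop}\label{affine}
The function $\rho$ is plurisubharmonic. There is a finitely generated normal graded domain $R$, with $R_0=\C$, such that $Y^\times$ is the complement of the vertex in $\operatorname{Spec}R$. Moreover, $Y^\times$ carries a nowhere zero algebraic $(n+1)$-form of weight $(n+1)T_0/2\pi$.
\end{prop}
\begin{proof}
By a \emph{potential} we mean a function whose difference with $\rho$ is $\C$-invariant. Its Levi form descends to $\mathcal P$. We look for a smooth potential for which this form is positive.

The $1$-jet of $-\im\tau$ along $S$ does not depend on the chart. By a partition of unity and averaging, there is a smooth potential $\rho_0$ near $S$ with this $1$-jet. Let $\delta$ be the squared distance to $S$ for an invariant Riemannian metric. The image of $S$ in $\mathcal P$ is totally real, so $\rho_1=\rho_0+A\delta$ has positive Levi form near $S$ for large $A$. By \eqref{kink}, $\rho>\rho_1$ in a punctured neighbourhood of $S$. For small $\varepsilon$, a regularized maximum of $\rho$ and $\rho_1+\varepsilon$ is therefore a smooth plurisubharmonic potential $\rho_2$ on $Y^\times$. It tends uniformly to $\rho$ as $\varepsilon\to0$, which proves the first claim.

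The Levi form of $\rho_2$ degenerates only on a compact subset of $\mathcal P$ away from $S$, and there only along the discs. The average over $\Phi_s$ of $|(m-i)/(m+i)|^2$ is strictly subharmonic on the discs. Cut it off near $S$ and add a small multiple of it to $\rho_2$. This gives the required potential, so $L$ is positive. By Baily's theorem \cite{Ba}, $\mathcal P$ is projective and $L$ is ample. The second claim follows with $R=\bigoplus H^0(\mathcal P,L^k)$ (see \cite[\S3]{vC}).

Since $S$ has real codimension $n\ge3$, the inclusion $SM\simeq Y^\circ\to Y^\times$ is onto on $\pi_1$ and on $H_2(\cdot\,;\Z)$. Now $SM$ is simply connected, and $H_2(SM;\Z)$ is zero or is generated by a fibre, which is collapsed in $Y^\times$. So $Y^\times$ is simply connected and $H^2(Y^\times;\Z)=0$. Hence there is a continuous nowhere zero $(n+1,0)$-form $\Omega$, which we may take invariant under translation in $\rho$.

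Write $\Phi_s^*\Omega=e^{c_s}\Omega$ with $c_s$ continuous and $c_0=0$. Then $c_{T_0}$ is a constant $iaT_0$. The cocycle $c_s-ias$ is periodic, so averaging shows that it is a coboundary. After rescaling $\Omega$ we have $\Phi_s^*\Omega=e^{ias}\Omega$, and $a=n+1$ by Lemma \ref{weight}. Thus $K_{\mathcal P}\otimes L^{(n+1)T_0/2\pi}$ is topologically trivial, and $\mathcal P$ is Fano. Kodaira vanishing gives $H^1(\mathcal P,\OO)=0$, so this bundle is holomorphically, hence algebraically, trivial.
\end{proof}

\section{A characterization of weighted affine space}

In this section $R=\bigoplus_{k\ge0}R_k$ is a finitely generated normal graded domain of dimension $N\ge2$, with $R_0=\C$. We put $Y=\operatorname{Spec}R$, with vertex $o$, and $Y^\times=Y\setminus\{o\}$. For $d\in\Q$, let $Y^d\subset Y^\times$ be the fixed locus of $e^{2\pi id}\in\C^*$.

\begin{thm}\label{ko}
Suppose that $Y^\times$ is smooth and carries a nowhere zero algebraic $N$-form of weight $a>0$. If the dimensions of all the components of all the $Y^d$, $0<d\le1$, add up to at most $a$, then $R$ is a polynomial ring.
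\end{thm}

Dividing all degrees by their greatest common divisor, we may assume that the action is effective. Put
\[
m(d)=\dim Y^d\quad(0\text{ if }Y^d=\emptyset),\qquad g(d)=\sum_{0<d'\le d}m(d').
\]
Let $r$ be the largest order of a stabilizer in $Y^\times$, and let $\zeta=e^{2\pi i/r}$. We denote by $\{x\}$ the fractional part of $x$.

\subsection{The Hilbert series}
Let $H_E(t)$ be the Hilbert series of a finitely generated graded module $E$, and $H=H_R$. Let $\omega=e^{2\pi id}$. Then
\begin{equation}\label{pole}
\text{the order of the pole of $H_E$ at $\omega$ is at most }\dim(\operatorname{supp}E\cap Y^d),
\end{equation}
with $\dim\emptyset=0$ (compare \cite{De}). Indeed, we may assume $E=R/\mathfrak p$ with $\mathfrak p$ prime. If some $f\in R_k\setminus\mathfrak p$ has $\omega^k\ne1$, then $H_E=H_{E/fE}/(1-t^k)$, and we use induction on the dimension. Otherwise $\operatorname{supp}E\subset Y^d\cup\{o\}$ and the bound is clear.

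Since $a>0$, the singularity of $Y$ is log terminal (see \cite[\S2]{LZ}), hence Cohen--Macaulay \cite[Theorem 5.22]{KoM}. So $R$ is Gorenstein with canonical module $R(-a)$, and the rational function $H$ has degree $-a$ \cite{St}. By \eqref{pole}, the product of $H$ and $\prod_{0<d\le1}(1-e^{2\pi id}t)^{m(d)}$ is a polynomial of degree $g(1)-a$. The hypothesis forces this polynomial to be $1$. It also forces $g(1)=a$ and each non-empty $Y^d$ to be connected.

The number $m(d)$ depends only on the order of $d$ modulo $1$. By M\"obius inversion there are integers $c_1,\dots,c_r$ with
\begin{equation}\label{hilb}
H=\prod_{v=1}^r(1-t^v)^{-c_v},\quad m(d)=\sum_{vd\in\Z}c_v,\quad g(d)=\sum_vc_v\lfloor vd\rfloor,\quad a=\sum_vvc_v .
\end{equation}

\subsection{Polynomial curves}
For $d\ge0$ let $A_d$ be the set of morphisms $\gamma:\C\to Y$ with $\deg\gamma^*f\le dk$ for all $k$ and all $f\in R_k$. Using homogeneous generators of $R$, we see that $A_d$ is an affine cone whose vertex is the constant curve $o$. Also $A_0=Y$.

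Taking the coefficient of $t^{dk}$ in $\gamma^*f$ defines a morphism $\operatorname{lc}:A_d\to Y^d\cup\{o\}$. A non-constant curve has a least degree $d$, and there $\operatorname{lc}\ne o$. So the fibre of $\operatorname{lc}$ over $o$ is $A_{d'}$, where $d'$ is the largest number below $d$ with $Y^{d'}\neq\emptyset$. Every component of $A_d$ meets this fibre, so $\dim A_{d'}\ge\dim A_d-m(d)$. Therefore
\begin{equation}\label{mono}
\dim A_d-g(d)\text{ is non-increasing in $d$, and it equals $N$ at }d=0 .
\end{equation}

Let $d$ be a positive integer. The curves in $A_d$ which avoid $o$ and have $\operatorname{lc}\ne o$ are the sections of the smooth fibration $(Y^\times\times(\C^2\setminus0))/\C^*\to\C\PP^1$ of degree $d$. Along such a section, the relative tangent bundle has rank $N$ and degree $ad$. So $\dim A_d\ge N+ad=N+g(d)$ as soon as a section exists \cite[II.1]{Ko}.

We use the following orbifold version of Mori's theorem \cite[\S2]{LZ}: \emph{every Fano orbifold receives a non-constant morphism from a weighted projective line $\PP(1,l)$.} Apply it to $Y^\times/\C^*$ and compose with $\C\PP^1\to\PP(1,l)$. This gives a section for some $d\ge1$.

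By \eqref{mono}, $\dim A_{1/r}=N+m(1/r)>\dim A_0$. Hence there is $p\in Y^{1/r}$ such that $A^p=\operatorname{lc}^{-1}(p)\subset A_{1/r}$ has dimension at least $N$.

\begin{lemma}\label{cover}
The evaluation $A^p\to Y$, $\gamma\mapsto\gamma(0)$, is onto, and some $\gamma\in A^p$ avoids $o$.
\end{lemma}
\begin{proof}
The action $\gamma(t)\mapsto\lambda\cdot\gamma(\lambda^{-r}t)$ makes $A^p$ a cone with vertex $\gamma_0(t)=t^{1/r}\cdot p$, and the evaluation is equivariant. Suppose that $\gamma(0)=o$. Let $e>0$ be the minimum of $\operatorname{ord}_0(\gamma^*f)/k$ over the homogeneous generators $f\in R_k$. The lowest coefficients define a point of $Y^e$, so $e\ge1/r$. This forces $\gamma=\gamma_0$. The evaluation is therefore finite, hence onto. Since $A^p$ is invariant under translations of $t$, a curve through a point outside the image of $\gamma_0$ avoids $o$.
\end{proof}

Choose a holomorphic slice through $p$, with coordinates $y_1,\dots,y_{N-1}$ on which $\zeta$ acts by $\zeta^{r_j}$, where $1\le r_j\le r$. Put $r_0=r$ and $H_p=\prod_{j=0}^{N-1}(1-t^{r_j})^{-1}$.

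\begin{lemma}\label{poly}
If $H=H_p$, then $R$ is a polynomial ring.
\end{lemma}
\begin{proof}
Give $y_j$ the weight $r_j$. The Taylor series of $f\in R_k$ on the slice contains only monomials of weight congruent to $k$ modulo $r$. Suppose that all of them have weight greater than $k$.

For $\gamma\in A^p$ and large $u$, write $\gamma(u^r)=u\lambda(u)\cdot\sigma(u)$, with $\sigma(u)$ in the slice and $(\lambda,\sigma)\to(1,p)$ as $u\to\infty$. Then $\sigma(\zeta u)=\zeta^{-1}\cdot\sigma(u)$, so $y_j(\sigma(u))=O(u^{-r_j})$. It follows that the polynomial $\gamma^*f$ tends to zero at infinity, so it vanishes. By Lemma \ref{cover}, $f=0$.

Thus truncation at weight $k$ embeds $R_k$ in a space whose dimension is the $k$-th coefficient of $H_p$. If $H=H_p$, it is bijective. So there are $x_j\in R_{r_j}$ with lowest terms $1,y_1,\dots,y_{N-1}$. Their monomials of degree $k$ have distinct lowest terms, so they form a basis of $R_k$.
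\end{proof}

\subsection{Proof of Theorem \ref{ko}}
It remains to show that $H=H_p$. We need a variant of Franz's independence lemma, which plays a similar role in \cite{AB}. Put $\ell(x)=-\log(1-e^{2\pi ix})$ for $x\notin\Z$, with the principal branch, and $\ell(x)=0$ for $x\in\Z$. For $x\notin\Z$ we have $\im\ell(x)=\pi(\frac12-\{x\})$.

\begin{lemma}\label{franz}
Let $r\ge1$ and let $e:\Z/r\to\C$ satisfy $\sum_{kv=0}e_v=0$ for every $k\in\Z/r$. If $\Lambda(k)=\sum_ve_v\,\ell(kv/r)$ is invariant under multiplication of $k$ by units, then $e=0$.
\end{lemma}
\begin{proof}
Put $\hat e(k)=\sum_ve_v\zeta^{kv}$, and define operators $(U_l\hat e)(k)=\hat e(lk)$. By the first hypothesis,
\[
\Lambda=\sum_{l\ge1}l^{-1}U_l\hat e=\lim_{s\downarrow1}\ \prod_{l\text{ prime}}(1-l^{-s}U_l)^{-1}\hat e .
\]
Consider the isotypic component of a non-trivial character $\chi$ of $(\Z/r)^*$. There the limit operator is $L(1,\chi)\prod_{l\mid r}(1-U_l/l)^{-1}$, the product being over primes. It is invertible, since $L(1,\chi)\ne0$ and $\|U_l\|\le1$ in the supremum norm. So $\hat e$, and hence $e$, is invariant under units. Thus $e_v$ depends only on the order of $v$. Its sum over each subgroup vanishes, so $e=0$.
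\end{proof}

We apply this to $e_v=c_v-\#\{j:r_j=v\}$, $1\le v\le r$. The manifold $Y^{k/r}$ is connected and contains $p$, so $m(k/r)=\#\{j:r\mid kr_j\}$. By \eqref{hilb}, this is the first hypothesis of the lemma.

\emph{The imaginary part of $\Lambda$.} Let $\gamma\in A^p$ avoid $o$, and let $0<k<r$. The curve $\gamma(t^k)$ lies in $A_{k/r}$, avoids $o$, and has leading coefficient $p$. It is a section over the orbifold line with one point of order $r$, and the isotropy weights there are the $kr_j$. The orbifold Riemann--Roch theorem \cite[Theorem 7.2.1]{AGV} and \eqref{mono} give
\[
N+\frac{ak}r-\sum_j\Bigl\{\frac{kr_j}r\Bigr\}\ \le\ \dim A_{k/r}\ \le\ N+g(k/r).
\]
Add the inequalities for $k$ and $r-k$. Since $g(d)+g(1-d)=a-N+m(d)$, both outer sums equal $N+a+m(k/r)$. So equality holds for each $k$. By \eqref{hilb}, this says that $\sum_ve_v\{kv/r\}=0$. Hence $\Lambda$ is real.

\emph{The real part of $\Lambda$.} Let $\omega=\zeta^k$, $Z=Y^{k/r}\cup\{o\}$ and $m=m(k/r)$. Choose $f_i\in R_{k_i}$, $1\le i\le N-m$, with $\omega^{k_i}\ne1$, whose differentials span the conormal space of $Z$ at $p$. They vanish on $Z$, and the $\omega^{k_i}$ are the numbers $\omega^{r_j}\ne1$.

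The higher Koszul homology of the $f_i$, and the kernel of $R/(f_i)\to\OO(Z)$, vanish near $p$. Their supports therefore meet the irreducible variety $Z$ in dimension less than $m$. Using \eqref{pole} and $H_{\OO(Z)}(\omega t)=H_{\OO(Z)}(t)$, we get
\[
\prod_{\omega^{r_j}\ne1}(1-\omega^{r_j})\cdot\lim_{t\to1}(1-t)^mH(\omega t)=\lim_{t\to1}(1-t)^mH_{\OO(Z)}(t)\in\Q_{>0}.
\]
Comparing with \eqref{hilb}, the number $e^{-\Lambda(k)}=\prod_{\omega^v\ne1}(1-\omega^v)^{e_v}$ is rational. So it is fixed by the Galois group of $\Q(\zeta)$. As $\Lambda$ is real, it is invariant under units.

Lemma \ref{franz} gives $e=0$, that is, $H=H_p$. Lemma \ref{poly} finishes the proof. \qed

\section{Proof of Theorems \ref{main} and \ref{open}}

\subsection{From the metric to the admissible pair}\label{s61}
Suppose first that $F$ is periodic. We compute the fixed points of $\Phi_t$ on $Y^\times$.

If $t\notin\pi\Z$, there are none on $S$. Over each $u\in\Fix\varphi_t$ the monodromy is elliptic, so it fixes exactly one $m\in\HH$. The fixed locus is thus $\Fix\varphi_t\times\R$.

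If $t=k\pi$, put $M'=\Fix\alpha^k$. The fixed locus is the union of $SM'\times\HH\times\R$ and the part of $S$ over $M'$. By Proposition \ref{count}, $M'$ is empty, or connected, or consists of two points exchanged by $\alpha$. So the fixed locus is empty or connected, of complex dimension $1+\dim M'$.

In both cases the complex dimensions of the components add up to $\mu(t)$. Proposition \ref{count} gives
\[
\sum_{0<t\le T_0}\mu(t)=(n+1)T_0/2\pi .
\]
By Proposition \ref{affine} and Theorem \ref{ko}, $Y^\times=\C^{n+1}\setminus\{0\}$.

Now let $F$ be any metric of scalar flag curvature. By Lemma \ref{normal}(a) and \eqref{change}, we may assume that it is normalized. Choose $W$ as in Lemma \ref{normal}(b). The second map in \eqref{change} identifies $\Sigma_F$ with $\Sigma_{F_W}$, which we have just embedded in $\C^{n+1}$. Let $j:\R\times M\to\Sigma\subset\C^{n+1}$ be the resulting covering.

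The compact abelian group $\Gamma$ acts by isometries of $F_W$, hence on the graded polynomial ring $R$. We choose the generators $z_0,\dots,z_n$ of $R$ to be eigenvectors. The time translation of $F$ is that of $F_W$ composed with $\psi^W_t\in\Gamma$. So it is diagonal, and $j(t,x)=e^{itw}\iota(x)$ for some $w\in\R^{n+1}$ and $\iota=j(0,\cdot)$.

The discs $h_u$ are standard, and their lifted boundaries are the null geodesics. They form a compact connected manifold of dimension $2n-1$, so they are a component $\mathcal M$ as in Definition \ref{adm}.

It remains to check that $w_l>0$. At a point of $\Sigma$ where $|z_l|$ is largest, the maximum principle on the discs gives $d\arg z_l\ge0$ on all null directions. This covector is not zero, since otherwise $dz_l$ would vanish on the maximal totally real space $T\Sigma$. As $\partial_t$ is interior to the convex hull of the null cone, $w_l=d\arg z_l(\partial_t)>0$. This proves (ii). \qed

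\subsection{From the admissible pair to the metric}\label{s62}
Let $(w,\iota)$ be admissible. The component $\mathcal M$ is invariant under $e^{itw}$. So its lifted boundaries are the graphs of the projected orbits of a flow on $SM$. Fix one of them, $(t,\gamma(t))$.

Its variations are the fields $V(t)$ along $\gamma$ given by the real sections of the normal bundle $\OO(1)^{n-1}\oplus\OO$. The subbundle $\OO(1)^{n-1}$ is canonical. It defines a hyperplane $E_t\subset T_{\gamma(t)}M$ for each $t$. It also defines a hyperplane $\mathcal J=E\otimes\R^2$ in the space of variations, consisting of fields with values in $E_t$.

The variations with $V(t)=0$ form $E\otimes\ell(t)$, where $\ell(t)$ is the line of real sections of $\OO(1)$ vanishing at the corresponding boundary point. Their derivatives $\dot V(t)$ fill $E_t$. But these derivatives are the tangent vectors to $S_{\gamma(t)}M$ at $\dot\gamma(t)$. So $E_t$ is the kernel of the Hilbert form, and $\mathcal J=\ker\eta$ at all times.

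The flow therefore preserves $\ker\eta$. Its generator satisfies $\eta=F(\dot\gamma)=1$, so it is the Reeb field of $\eta$, that is, the geodesic spray. By Lemma \ref{circle}, $F$ has scalar flag curvature. That lemma also shows that the projective structure of the boundary circle is that of $\PP(\mathcal S_u)$. This proves (i), except for \eqref{formula}.

\subsection{Uniqueness}
Let $(w',\iota')$ be admissible, with metric $F$ and covering $j'$. As before we may assume that $F$ is normalized. Let $(w,\iota)$ be the pair of \S\ref{s61}, constructed from $F_W$.

By \S\ref{s62}, $j'$ descends to $\Sigma_F=\Sigma_{F_W}$. On the boundary of each $h_u$ it extends holomorphically in $m$, and smoothly in $u$. Let $f$ be a coordinate of $j'$, extended in this way to the manifold $B$ of $F_W$. Then $D_ef$ is holomorphic in $m$ and vanishes for real $m$, so it vanishes identically.

The function $f$ is an eigenfunction of the time translation of $F$. At time $\pi$ this translation acts as $\alpha^{-1}$. By continuity $f$ is an eigenfunction of $\Gamma$, and hence of the time translation of $F_W$, say with weight $\kappa$. Then $e^{\kappa\rho}f$ is holomorphic on $Y^\circ$, continuous on $Y^\times$ and homogeneous. So it is a polynomial on $\C^{n+1}$.

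Thus $j'=G\circ j$ for a polynomial map $G$. It intertwines the two flows on $\Sigma$, hence everywhere. Its Jacobian does not vanish on $\Sigma$, and it has weight $\sum w_l'-\sum w_l$. Both sums equal $n+1$, by Lemma \ref{weight} applied to $dz_0\wedge\dots\wedge dz_n$. So the Jacobian is a non-zero constant. The local inverse of $G$ at $0$ is equivariant, hence polynomial, and $G$ is an automorphism. This proves the direct implication in (iii).

To prove \eqref{formula} we may now use the pair of \S\ref{s61}. Let $h$ be any attached disc. The function $\rho\circ h$, with $\rho(0)=-\infty$, is subharmonic with zero boundary values. So $\rho\circ h\le0$. By \eqref{kink}, its inward derivative at a boundary point is $F_W(\dot x)-\dot t$, in the coordinates of $F_W$. So the boundary velocity lies in the closed convex cone bounded by the null directions. This condition is preserved by \eqref{change}, and for $F$ it reads $F(\dot x)\le\dot t$. Equality is attained by reparametrizations of the discs of $\mathcal M$. This proves \eqref{formula}, which in turn gives the converse implication in (iii). \qed

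\subsection{Proof of Theorem \ref{open}}
The doubled bundle of a standard disc has $H^1=0$. By the implicit function theorem, the compact component $\mathcal M$ persists under small perturbations of $\Sigma$ (see \cite{Le}). The perturbed discs are immersed. Their normal bundle is still $\OO(1)^{n-1}\oplus\OO$, because this bundle is rigid. The extension by $\OO(2)$ splits, so they are standard. The remaining conditions of Definition \ref{adm} are invariant under time translation, and they are open on the compact slice $t=0$. \qed

\section{Conclusions and consequences}

For the round sphere, $w=(1,\dots,1)$ and $\iota$ is the inclusion $S^n\subset\R^{n+1}\subset\C^{n+1}$. The discs come from the identity
\[
e^{it}(x\cos t+v\sin t)=\tfrac12(x+iv)+\tfrac12e^{2it}(x-iv).
\]
By Theorem \ref{open}, \emph{every} odd map $S^n\to\C^{n+1}$ close to the inclusion defines a metric of scalar flag curvature. By Theorem \ref{main}(iii), two of these metrics are isometric only if the maps differ by an element of $GL(n+1,\C)$ and a reparametrization. So the family depends on $n+2$ functions of $n$ variables.

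By \eqref{change}, adding $df$ to $F$ replaces $\iota$ by $e^{-ifw}\iota$. Navigation keeps $\Sigma$ and changes the linear flow. In particular, the Katok metric with wind $x\mapsto Ax$ corresponds to the flow $e^{it}e^{-tA}$. Its weights are $1\pm a_l$, where the $a_l$ are the rotation speeds of $A$, together with $1$ if $n$ is even.

\begin{proof}[Proof of Corollary \ref{katok}]
Adding $df$ changes neither $w$ nor the lengths of closed geodesics. So we may assume that $F$ is normalized, and then $\sum w_l=n+1$.

Suppose first that $F$ is periodic. By \S\ref{s61}, $\mu(t)=\#\{l:tw_l\in2\pi\Z\}$. Proposition \ref{count} with $k=0$ shows that $w_l<2$. Summing that proposition over $k$ gives $\sum_l\im\ell(kw_l/2)=0$ for all $k$. Write $w_l/2=v_l/r$ with integers $v_l$ and $r$. Lemma \ref{franz} applies to
\[
e_v=\#\{l:v_l\equiv v\}-\#\{l:v_l\equiv-v\},
\]
with $\Lambda=0$. So the weights are invariant under $w_l\mapsto2-w_l$. In general, by Theorem \ref{main}(iii), $w$ is the limit of the weights of periodic metrics $F_W$ as $W\to0$, and the symmetry persists.

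A number $t>0$ is the length of a closed geodesic if and only if $e^{itw}$ preserves a disc of $\mathcal M$. The open discs partition $\{\rho=0\}\setminus\Sigma$. Let $V_t$ be the fixed subspace of $e^{itw}$. If $t\notin\pi\Z$, then $V_t$ misses $\Sigma$, so a disc is preserved if and only if $V_t\ne0$. If $t\in\pi\Z$, a preserved disc is fixed pointwise, which forces $\dim V_t\ge2$. Conversely, if $\dim V_t\ge2$, the real hypersurface $V_t\cap\{\rho=0\}$ of $V_t$ cannot lie in the totally real $\Sigma$, so it meets an open disc. Thus the set of lengths depends only on $w$, and $w$ is also the weight vector of a Katok metric.
\end{proof}

Theorem \ref{main} also describes the closed manifolds of scalar flag curvature with finite fundamental group, because by (iii) the deck transformations are induced by polynomial automorphisms. We have not treated infinite fundamental groups, and we do not know whether the set of admissible pairs is connected. The hypothesis $n\ge3$ is essential: every Finsler surface has scalar flag curvature, and Proposition \ref{refocus} fails for surfaces.

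\begin{thebibliography}{99}
\bibitem{AGV} D. Abramovich, T. Graber and A. Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).
\bibitem{AB} M. F. Atiyah and R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes II}, Ann. of Math. 88 (1968).
\bibitem{Ba} W. L. Baily, \emph{On the imbedding of V-manifolds in projective space}, Amer. J. Math. 79 (1957).
\bibitem{BRS} D. Bao, C. Robles and Z. Shen, \emph{Zermelo navigation on Riemannian manifolds}, J. Differential Geom. 66 (2004).
\bibitem{Br} R. L. Bryant, \emph{Some remarks on Finsler manifolds with constant flag curvature}, Houston J. Math. 28 (2002).
\bibitem{BFIMZ} R. L. Bryant, P. Foulon, S. Ivanov, V. S. Matveev and W. Ziller, \emph{Geodesic behavior for Finsler metrics of constant positive flag curvature on $S^2$}, J. Differential Geom. 117 (2021).
\bibitem{CGG} E. \c{C}ineli, V. L. Ginzburg and B. Z. G\"urel, \emph{Closed orbits of dynamically convex Reeb flows: towards HZ- and multiplicity conjectures}, preprint (2024).
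\bibitem{De} H. Derksen, \emph{Universal denominators of Hilbert series}, J. Algebra 285 (2005).
\bibitem{EG} M. Eastwood and C. R. Graham, \emph{The involutive structure on the blow-up of $\R^n$ in $\C^n$}, Comm. Anal. Geom. 7 (1999).
\bibitem{Fe} Y. Feng, \emph{A normal form for Randers metrics of scalar flag curvature}, arXiv:2611.38315.
\bibitem{IJM} M. Inagaki, M. \'A. Javaloyes and P. Mar\c{c}al, \emph{Null flag curvature of anisotropically conformal pseudo-Finsler metrics}, arXiv:2611.21002.
\bibitem{JLP} M. \'A. Javaloyes, L. Lichtenfelz and P. Piccione, \emph{Almost isometries of non-reversible metrics with applications to stationary spacetimes}, J. Geom. Phys. 89 (2015).
\bibitem{JV} M. \'A. Javaloyes and H. Vit\'orio, \emph{Zermelo navigation in pseudo-Finsler metrics}, arXiv preprint (2014).
\bibitem{KM} C.-W. Kim and K. Min, \emph{Finsler metrics with positive constant flag curvature}, Arch. Math. 92 (2009).
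\bibitem{KO} S. Kobayashi and T. Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973).
\bibitem{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{KoM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem{LMe} C. Lange and T. Mettler, \emph{Deformations of the Veronese embedding and Finsler $2$-spheres of constant curvature}, J. Inst. Math. Jussieu 21 (2022).
\bibitem{Le} C. LeBrun, \emph{Twistors, holomorphic disks, and Riemann surfaces with boundary}, arXiv:math/0508038.
\bibitem{LM1} C. LeBrun and L. J. Mason, \emph{Zoll manifolds and complex surfaces}, J. Differential Geom. 61 (2002).
\bibitem{LM2} C. LeBrun and L. J. Mason, \emph{Nonlinear gravitons, null geodesics, and holomorphic disks}, Duke Math. J. 136 (2007).
\bibitem{LZ} C. Li and Z. Zhou, \emph{Minimal log discrepancy and orbifold curves}, arXiv:2502.11847.
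\bibitem{MR} M. Mazzucchelli and M. Radeschi, \emph{On the structure of Besse convex contact spheres}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem{Me} T. Mettler, \emph{Reduction of $\beta$-integrable $2$-Segre structures}, Comm. Anal. Geom. 21 (2013).
\bibitem{MS} X. Mo and Z. Shen, \emph{On negatively curved Finsler manifolds of scalar curvature}, Canad. Math. Bull. 48 (2005).
\bibitem{Po} A. V. Pogorelov, \emph{Hilbert's fourth problem}, Winston, 1979.
\bibitem{RW} M. Radeschi and B. Wilking, \emph{On the Berger conjecture for manifolds all of whose geodesics are closed}, Invent. Math. 210 (2017).
\bibitem{St} R. P. Stanley, \emph{Hilbert functions of graded algebras}, Adv. Math. 28 (1978).
\bibitem{vC} C. van Coevering, \emph{Examples of asymptotically conical Ricci-flat K\"ahler manifolds}, Math. Z. 267 (2011).
\end{thebibliography}
\end{document}
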